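# On the Weak-Coupling Limit for an Inhomogeneous Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Bose gas in $\mathbb R^3$ in the weak-coupling scaling, starting from a spatially inhomogeneous quasi-free state with occupation numbers of order one. We prove that, on a fixed interval of macroscopic time, the Wigner functions of the exact Schrödinger evolution factorize and converge to the solution of the Uehling–Uhlenbeck equation. No noise is added and no a priori bound on the evolved state is assumed. The interaction must have no forward scattering. This covers a single species whose pair potential is modified only at vanishingly small momentum transfers, and a binary mixture with a fixed local pair potential whose Fourier transform vanishes near the origin.

## 1. Introduction

The kinetic description of a weakly interacting Bose gas goes back to Nordheim [N] and to Uehling and Uhlenbeck [UU]. Their equation (U-U below) for the density $f(\tau,x,k)$ in position and momentum is

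$$
\partial_\tau f+k\cdot\nabla_xf=\int dk_*\,dk'\,dk'_*\;W\,\Big\{f'f'_*(1+8\pi^3f)(1+8\pi^3f_*)-ff_*(1+8\pi^3f')(1+8\pi^3f'_*)\Big\}. \tag{1.1}
$$

Here $f_*,f',f'_*$ are the values of $f$ at the momenta $k_*,k',k'_*$. For a pair potential $\phi$, with $\hat\phi(k)=\int e^{-ik\cdot x}\phi\,dx$,

$$
W=\frac1{8\pi^2}\big[\hat\phi(k'-k)+\hat\phi(k'-k_*)\big]^2\,\delta(k+k_*-k'-k'_*)\,\delta\big(\tfrac12(k^2+k_*^2-k'^2-k_*'^2)\big). \tag{1.2}
$$

It is conjectured [S] that (1.1) follows from the Schrödinger equation when the potential has size $\sqrt\varepsilon$, space and time are measured in units $\varepsilon^{-1}$, and $\varepsilon\to0$.

Formal or conditional derivations are given in [H], [ESY], and the leading terms of the perturbation series are analyzed in [LS]. Agreement at second order in the potential was proved by Ho and Landau [HL] for homogeneous Fermi gases. Benedetto, Castella, Esposito and Pulvirenti [BCEP2] proved it for inhomogeneous states and both statistics, and their paper is our starting point. For Maxwell–Boltzmann statistics, where the cubic terms are absent, the series converges term by term [BCEP1], [BCEP3], and Chen and Holmer [CH] obtain the limit under regularity hypotheses on the many-body solution. Recently Madsen, Nam, Spohn and Tran [MNST] controlled the exact dynamics of lattice fermions at short kinetic times, for the two-point time correlation in equilibrium.

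More is known for classical waves. Deng and Hani [DH1], [DH2] derived the homogeneous wave kinetic equation. Inhomogeneous problems are treated in [ACG] below the kinetic time, in [HRST] with stochastic forcing, and in [HSZ] for an equation whose self-interactions have been removed.

In this paper we derive the inhomogeneous U-U equation for bosons from the unitary dynamics, up to a macroscopic time independent of $\varepsilon$. We know of no earlier published derivation of this kind. The result falls short of the full conjecture in three respects: the time is short, fermions are not covered, and the forward-scattering (Hartree–Fock) part of the interaction must be absent.

The main difficulty is the remainder of the perturbation series. It involves the unknown evolved state, and away from equilibrium no stationary state is available to bound it. We avoid it by constructing an approximate wave function. In the Bargmann representation we exponentiate the connected diagrams, as in coupled-cluster theory [CK]. The squared modulus of this function is transported by a classical flow, as in Bohm's mechanics [B]. We cut the function off outside the typical trajectories of that flow, and unitarity then shows that it is close to the true state.

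This construction needs a bound on sums of arbitrary diagrams. As in [DH1], we show that the factorial growth of their number is offset by powers of $\varepsilon$, but our proof is different. We read a diagram as a product of operators, in the spirit of the tensor norms of [DNY], and count diagrams by means of Tutte's decomposition. Related counting problems occur in tensor models [GS], from which we borrow the word "melonic".

Section 2 introduces the system and Section 3 states the theorem. Sections 4 and 5 estimate diagrams, Section 6 controls the remainder, and Section 7 identifies the limit.

## 2. The particle system

The one-particle space $\mathfrak h$ is $L^2(\mathbb R^3)$, with one copy for each species. We work in the bosonic Fock space over $\mathfrak h$, with number operator $\mathcal N$. On the $n$-particle sector,

$$
H=\sum_{i=1}^n\frac{p_i^2}{2m_i}+\lambda\sum_{i<j}\mathsf v_{ij},\qquad \lambda=\sqrt\varepsilon .
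$$

The two-body operator $\mathsf v$ preserves the species of each particle. Its kernel from momenta $(k_3,k_4)$ to $(k_1,k_2)$ is

$$
(2\pi)^{-3}\,\delta(k_1+k_2-k_3-k_4)\,U(k_1,k_2,k_3,k_4).
$$

Let $\phi$ be real and even, with $\hat\phi\in C_c^\infty$. We consider two models.

**Model A.** There is one species, of mass $1$, and
$$
U=\hat\phi(k_1-k_3)\,\chi\Big(\frac{k_1-k_3}\kappa\Big)\chi\Big(\frac{k_1-k_4}\kappa\Big),\qquad \kappa\to0,\quad\kappa\ge\varepsilon^{1/4}.
$$
Here $\chi$ is smooth, real and even, vanishes for $|K|\le1$, and equals $1$ for $|K|\ge2$. The kinetic equation is exactly (1.1)–(1.2).

**Model B.** There are two species with different masses. Particles of different species interact through $\phi(x_1-x_2)$, where $\hat\phi$ vanishes near $0$. Particles of the same species do not interact. Thus $H$ is an ordinary Schrödinger operator. The kinetic equation for the species of mass $m$ is (1.1) with transport term $(k/m)\cdot\nabla_x$, with starred quantities referring to the other species, and with
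$$
W=\frac1{4\pi^2}\hat\phi(k'-k)^2\,\delta(k+k_*-k'-k'_*)\,\delta\Big(\frac{k^2-k'^2}{2m}+\frac{k_*^2-k_*'^2}{2m_*}\Big). \tag{2.1}
$$

In both models $\mathsf v$ is bounded and self-adjoint, and for small $\varepsilon$ the following hold.

- **(V1)** $U$ is the Fourier transform of a complex measure of bounded total variation, and $U=0$ for $|k_1-k_3|\ge C$.
- **(V2)** If $i\in\{1,2\}$ and $j\in\{3,4\}$ have the same mass, the kernel of $\mathsf v$ vanishes for $|k_i-k_j|<\varepsilon^{1/4}$.

We use the interaction picture. The kernel of $\mathsf v(t)$ is that of $\mathsf v$ multiplied by $e^{it\Omega}$, where
$$
\Omega=\sum_i\sigma_i\frac{k_i^2}{2m_i},\qquad\sigma=(+,+,-,-).
$$
We write $V(t)=\lambda\sum_{i<j}\mathsf v_{ij}(t)$.

Let $\mathrm{Op}(g)$ be the Weyl quantization of $g(\varepsilon x,k)$, diagonal in the species. The initial state is quasi-free, with one-particle density matrix
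$$
\gamma=\mathrm{Op}(8\pi^3f_0^\varepsilon)\ge0 .
$$
Equivalently, it is the mixture $\mathbb E|u\rangle\langle u|$ of coherent states, where $u\in\mathfrak h$ is a centered complex Gaussian vector with covariance $\gamma$. The mean number of particles is of order $\varepsilon^{-3}$.

If $\rho_j(t)$ are the reduced density matrices of the state evolved by $H$, the rescaled Wigner functions are defined by
$$
\int J\,f_j^\varepsilon(\tau)=\varepsilon^{3j}\,\mathrm{Tr}\big[\mathrm{Op}(J)\rho_j(\tau/\varepsilon)\big].
$$

## 3. The main result

**Assumptions.** The functions $f_0^\varepsilon$ converge to $f_0$ in the Schwartz class. They vanish for $k$ outside a fixed ball, and their Fourier transforms in $x$ are supported in $|\xi|\le\varepsilon^{-1/2}$.

Every nonnegative Schwartz function with compact support in $k$ is such a limit (see the Appendix). No smallness is required.

**Theorem.** *Consider Model A or Model B under these assumptions. There is $T>0$ such that the U-U equation with datum $f_0$ has a unique mild solution $f$ on $[0,T]$ with $\langle k\rangle^4f$ bounded, and*
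$$
\lim_{\varepsilon\to0}f_j^\varepsilon(\tau)=f(\tau)^{\otimes j}
$$
*in the sense of tempered distributions, for every $j\ge1$ and every $\tau\in[0,T]$.*

We first reduce the theorem to three propositions. Throughout, $T\le1$, $t=\tau/\varepsilon\le t_*:=T/\varepsilon$, and $\varepsilon$ is small after $T$ has been fixed. Constants $C$ do not depend on $\varepsilon$ or $T$.

**The kinetic series.** On the support of $W$, the products $\langle k\rangle\langle k_*\rangle$ and $\langle k'\rangle\langle k'_*\rangle$ are comparable. Also $\int W\,dk'dk'_*\le C$. Hence the collision term is a bounded polynomial map for the norm $\|\langle k\rangle^4f\|_\infty$. For small $T$ the mild solution therefore exists, is unique, and is the sum of its Duhamel series:
$$
f(\tau,x+\tau k/m,k)=\sum_{r\ge0}f^{(r)}(\tau,x,k),
$$
where $f^{(r)}$ contains $r$ factors $W$.

**Observables.** Let $o=\mathrm{Op}(J)$, where $J=\prod_{a=1}^3J_a(x_a,k_a)$ refers to one species and the Fourier transform of each $J_a$ in $x_a$ is in $C_c^\infty(\mathbb R^2)$. Such functions span a dense subspace of the Schwartz class. Let $o'$ be of the same type. We consider
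$$
O=d\Gamma(o)\qquad\text{and}\qquad O=\,:\!d\Gamma(o)\,d\Gamma(o')\!:\,,
$$
where $d\Gamma$ denotes second quantization and the colons denote normal ordering.

**Reduction to finitely many modes.** Put $\eta=1/\lceil e^{|\log\varepsilon|^2}\rceil$. Let $P$ project onto the functions of $k$ that are constant on the cubes of the grid $\eta\mathbb Z^3$ and vanish outside $[-1/\eta,1/\eta]^3$. Its rank is $d\le C\eta^{-6}$.

Replace $\mathsf v(t)$ by $P^{\otimes2}\mathsf v(t)P^{\otimes2}$ and $u$ by $Pu$. We show in the Appendix that this changes the expectation of $O$, and each fixed term of its Dyson series, by $O(\varepsilon^\infty)$. From now on $\langle O\rangle_t$ is the expectation in this reduced model. We write $c_n(o)$, or $c_n(o,o')$, for the term of order $n$ of its Dyson series.

In the following statements $T$ is small enough, independently of $o$ and $o'$.

**Proposition 1.** *For $n\le|\log\varepsilon|^5$,*
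$$
|c_n(o)|+\Big|c_n(o,o')-\sum_{a+b=n}c_a(o)c_b(o')\Big|\le C_{J,J'}\,\varepsilon^{-3}2^{-n}.
$$

**Proposition 2.** *There is an integer $N$ of order $|\log\varepsilon|^2$ such that $\langle O\rangle_t=\sum_{n\le N}c_n+O(\eta)$.*

**Proposition 3.** *For fixed $r$, we have $\varepsilon^3c_{2r}(o)\to\int Jf^{(r)}(\tau)$ and $\varepsilon^3c_{2r+1}(o)\to0$.*

*Proof of the Theorem.* Let $X=\varepsilon^3d\Gamma(o)$. By the propositions and dominated convergence, its expectation in the original model tends to $\sum_r\int Jf^{(r)}(\tau)$.

Take $o'=o^*$. Normal ordering changes $\langle X^*X\rangle$ by $O(\varepsilon^3)$, so Propositions 1 and 2 give
$$
\langle X^*X\rangle-|\langle X\rangle|^2=O(\varepsilon^3).
$$
The moments of $\varepsilon^3\mathcal N$ are bounded and conserved. By the Schwarz inequality, the expectation of any product $X_1\cdots X_j$ therefore factorizes in the limit, with or without normal ordering. This proves the claim for products of our test functions.

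Finally, $|\int Jf_j^\varepsilon|\le C_j\|\hat J\|_{L^1}$, so the claim extends to all Schwartz functions. ∎

## 4. Diagrams: the basic estimate

A *closed diagram* $G$ with $n$ vertices consists of the following data.

- Each vertex $v$ has a time $t_v\in[0,t_*]$ and stands for $\lambda\mathsf v(t_v)$. It has creation slots $1,2$ and annihilation slots $3,4$, each with a species.
- Each annihilation slot is joined to a creation slot by a *line*. The line carries $P$ and at most five factors chosen among $\gamma,o,o'$, possibly separated by further factors $P$. Each of $o,o'$ occurs at most once in $G$. A line carrying $\gamma$, $o$ or $o'$ is *anchored*.
- Linking slot $1$ to slot $3$ and slot $2$ to slot $4$ at each vertex divides the lines into closed *strands*. We require each strand to contain an anchored line.

Contracting all indices gives a function of the times. We integrate it over a region defined by inequalities $t_u<t_v$ or $t_u<t$, in which each vertex is the smaller member at most $C$ times. Some times may be *frozen*, that is, held fixed instead of being integrated. The result is denoted by $I_G$. All bounds below are uniform in these choices.

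We assume that $G$ is connected and that $1\le n\le|\log\varepsilon|^5$. A connected multigraph without self-loops or cut vertices will be called a *block*.

**Lemma 1.** *If $G$ is not a block, then $I_G=0$.*

*Proof.* Let $v$ be a cut vertex. A component of $G-v$ has as many creation slots as annihilation slots of each species. It is therefore attached to $v$ by exactly one slot of each kind, and these have the same species.

Vertices conserve momentum, and a line changes it by at most $C\sqrt\varepsilon$. The momenta in the two slots thus differ by at most $Cn\sqrt\varepsilon<\varepsilon^{1/4}$, and (V2) applies. A self-loop is treated in the same way. ∎

Let $e$ be a line of a block. An ordering of the vertices is *admissible* for $(G,e)$ if the ends of $e$ come first and last, and every other vertex has both an earlier and a later neighbour. Such an ordering always exists, by the $st$-numbering theorem [LEC].

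Cut $e$, and regard its halves as an input of the first vertex and an output of the last. Direct the other lines from earlier to later vertices. Each vertex then has $j\in\{1,2,3\}$ inputs. We call it *balanced* if $j=2$. Let $b(G,e)$ be the largest number of balanced vertices in an admissible ordering. These orderings are unrelated to the order of the times.

**Lemma 2.** *For a block,*
$$
|I_G|\le\nu\,(C\sqrt T)^n\,\varepsilon^{b(G,e)/20}, \tag{4.1}
$$
*with $\nu=C\eta^{-6}$ in general and $\nu=C\varepsilon^{-3}$ if $e$ carries $o$. The test functions affect only the constant in $\nu$ and the required smallness of $\varepsilon$.*

The proof uses the fact that the free evolution factorizes over the three coordinate directions. A function of $r$ momenta is a *product vector* if it has the form $\xi=\xi^1\otimes\xi^2\otimes\xi^3$, where $\xi^a\in L^2(\mathbb R^r)$ depends on the $a$-th components of the momenta. We denote the corresponding projective tensor norm by $\|\cdot\|_\times$.

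Fix $\vartheta\in C_c^\infty(\mathbb R)$ whose integer translates sum to $1$. An *elementary vertex* is $E(s)=E^1(s)\otimes E^2(s)\otimes E^3(s)$, where each factor has a one-dimensional kernel of the form
$$
\delta\Big(\sum_i\sigma_ik_i\Big)\prod_{i=1}^4\vartheta(k_i-c_i)\,e^{i\sigma_isk_i^2/2m_i+iy_ik_i},\qquad|c_i|\le Cn .
$$
We view it as an operator from $j$ slots to the other $4-j$, acting as the identity on any further variables.

The case $j=2$ is *degenerate* if the inputs have opposite signs $\sigma_i$ and equal masses. The outputs then have the same property. In this case we include in $E$ the indicator function of $\max_a|K_a|\ge\kappa_0:=\frac12\varepsilon^{1/4}$, where $K$ is the difference of the input momenta. This is allowed by (V2).

**Lemma 3.** *Let $\xi$ be a unit product vector. Then $\|E(s)\xi\|_\times\le C$, and*
$$
\int_0^{t_*}\|E(s)\xi\|_\times\,ds\le\begin{cases}Ct_*,&j=1,\\ C,&j=3.\end{cases}
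$$
*If $j=2$ and $|h(s)|\le1$, then*
$$
\Big\|\int_0^{t_*}h(s)E(s)\xi\,ds\Big\|_\times\le C\sqrt n\,\varepsilon^{-7/16}.
$$

*Proof.* In one coordinate, write $E^a(s)=C_{\rm out}(s)^*C_{\rm in}(s)$. The operator $C_{\rm in}(s)$ multiplies by the factors belonging to the inputs and integrates over $\sum_{\rm in}\sigma_ik_i=K$, leaving a function of $K$. The operator $C_{\rm out}(s)$ is defined likewise.

The product $C_{\rm in}(s)C_{\rm in}(s')^*$ is multiplication by
$$
c(K,s-s')=\int\delta\Big(K-\sum_{\rm in}\sigma_ik_i\Big)\prod_{\rm in}|\vartheta(k_i-c_i)|^2e^{i\sigma_i(s-s')k_i^2/2m_i}\,dk_i .
$$
This function is bounded. That gives the fixed-time estimate and the case $j=1$.

On the hyperplane of integration, the quadratic phase is nondegenerate exactly when $\sum_{\rm in}\sigma_im_i\ne0$. For $j=3$ this always holds, since $m_1+m_2=m_3+m_4$. Thus $|c(K,s)|\le C\langle s\rangle^{-1}$, and this function belongs to $L^{3/2}(ds)$. The $TT^*$ argument and Young's inequality give
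$$
\int\|C_{\rm in}(s)\xi^a\|^3\,ds\le C\|\xi^a\|^3 .
$$
Hölder's inequality for the three coordinates proves the case $j=3$.

For nondegenerate $j=2$ we have $|c|\le C\langle s\rangle^{-1/2}$. The same argument gives the bound $Ct_*^{1/4}$, which suffices.

In the degenerate case the phase is linear, and $|c(K,s)|\le C\langle sK\rangle^{-2}$. Hence we have the Kato smoothing estimate
$$
\int\|1_{|K|\ge\beta}\,C_{\rm in}(s)\xi^a\|^2\,ds\le C\beta^{-1}\|\xi^a\|^2, \tag{4.2}
$$
and the same for $C_{\rm out}$. Put $\delta=\varepsilon^{5/8}$, and split the range of each $|K_a|$ at $\delta$ and at $\kappa_0$. We may assume that $|K_1|\ge\kappa_0$.

If $|K_2|\ge\delta$ or $|K_3|\ge\delta$, we use (4.2) in two coordinates. This gives $C(\kappa_0\delta)^{-1/2}=C\varepsilon^{-7/16}$.

Otherwise $E^2(s)$ and $E^3(s)$ contain only time frequencies of size at most $\omega=Cn\delta$. By the sampling formula there is a fixed Schwartz function $\varphi$ such that
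$$
E^a(s)=\sum_{l\in\mathbb Z}\varphi_l(s)\,E^a(l/\omega),\qquad\varphi_l(s)=\varphi(\omega s-l),\quad a=2,3.
$$
The integral becomes a sum of product vectors,
$$
\sum_{l,l'}\Big[\int_0^{t_*}h\,\varphi_l\varphi_{l'}\,E^1(s)\xi^1\,ds\Big]\otimes E^2(l/\omega)\xi^2\otimes E^3(l'/\omega)\xi^3 .
$$
Let $F(s)=\|1_{|K|\ge\kappa_0}C_{\rm in}(s)\xi^1\|$. By the dual of (4.2), the bracket has norm at most $C\kappa_0^{-1/2}\|\varphi_l\varphi_{l'}F\|_{L^2(0,t_*)}$. Divide $[0,t_*]$ into intervals of length $1/\omega$, sum over $l,l'$, and apply the Schwarz inequality to the sum over intervals. Using (4.2) again, we obtain
$$
C\kappa_0^{-1}(1+\omega t_*)^{1/2}\le C\sqrt n\,\varepsilon^{-7/16}.\qquad∎
$$

*Proof of Lemma 2.* Insert the partition of unity built from $\vartheta$ at every slot. The momentum on an anchored line is bounded, and it changes by a bounded amount at each step along a strand. So only $C^n$ terms are nonzero, and in these terms all momenta are $O(n)$.

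By (V1), each vertex is now a superposition of elementary vertices, with total weight at most $C\lambda$. Each line is a superposition, with bounded total weight, of tensor products of one-dimensional contractions. Indeed $P$ is such a product, and $\gamma,o,o'$ are superpositions of Weyl translations.

Choose an admissible ordering with $b=b(G,e)$ balanced vertices. We first separate their unfrozen times from the remaining ones. The inequalities between one such time and the remaining times reduce to two: it lies above a maximum and below a minimum. There are at most $Cb$ inequalities among the balanced times themselves. For each of these $O(b)$ inequalities we use
$$
1_{s<s'}=\sum_{\ell}\ \sum_{\Delta\text{ of generation }\ell}1_{\Delta_-}(s)\,1_{\Delta_+}(s'),
$$
where $\Delta$ runs over the dyadic subintervals of $[0,t_*]$ and $\Delta_\pm$ are its halves. If we attach an independent random sign to each $\Delta$, the inner sum becomes an average of products $h(s)h'(s')$ with $|h|,|h'|\le1$.

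We stop at intervals of length $\varepsilon^{3n}$, which takes $O(n|\log\varepsilon|)$ generations. By the fixed-time bound of Lemma 3, stopping changes a matrix element of the cut diagram between unit product vectors by at most $C^n\varepsilon^{2n}$, which is negligible. Thus, at a cost $(n|\log\varepsilon|)^{Cb}$, the indicator of the time region is replaced by a product of bounded functions of the individual balanced times and one bounded function of the remaining times.

Now start from a unit product vector at the input, and apply the vertices in order. Take absolute values in the unbalanced times, and use Lemma 3 at each step. Vertices with $j=1,3,2$ contribute, respectively,
$$
C\lambda t_*,\qquad C\lambda,\qquad C\sqrt n\,\varepsilon^{1/16}.
$$
Frozen vertices obey the same bounds.

The cut diagram has one input and one output, so the numbers of vertices with $j=1$ and $j=3$ are equal. Since $\lambda^2t_*=T$, the cut diagram $\Gamma$ satisfies
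$$
|\langle\xi',\Gamma\xi\rangle|\le(C\sqrt T)^n\varepsilon^{b/20} \tag{4.3}
$$
for unit product vectors $\xi,\xi'$.

Summing over the product basis of $P\mathfrak h$ gives (4.1) with $\nu=C\eta^{-6}$. If $e$ carries $o$, we use instead the singular value decompositions of its three one-dimensional factors, each of which has trace norm $O(1/\varepsilon)$. ∎

Lemma 1 and (4.3) hold, with the same proofs, when $P$ is replaced by $1$.

## 5. Diagrams: counting

We use two operations on 4-regular blocks.

- **(R1)** If $u,v$ are joined by exactly three edges, delete them and join their two other neighbours by an edge.
- **(R2)** If $u,v$ are joined by exactly two edges and $G-\{u,v\}$ is connected, delete these two edges and merge $u$ with $v$.

Both produce 4-regular blocks. In (R1) the two neighbours are distinct, since a common neighbour would be a cut vertex or carry a self-loop. A block is *melonic* if repeated use of (R1) reduces it to the block with two vertices.

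**Lemma 4.**

(a) *Up to isomorphism, there are at most $C^nn^{Cb}$ pairs $(G,e)$ in which $G$ is a 4-regular block with $n$ vertices and $b(G,e)=b$.*

(b) *If $G$ is not melonic, then $b(G,e)\ge1$ for some $e$.*

*Proof.* We begin with two preliminary facts.

*Lifting an ordering.* To undo (R1) on an edge other than $e$, insert the two vertices just after the earlier end of that edge. To undo it on $e$, put them at the beginning and take the new closing edge as $e$.

To undo (R2) at a vertex $x$, replace $x$ by $u,v$ consecutively. Order them so that the first has an input of $x$ and the second has an output of $x$. This is possible because $x$ has both inputs and outputs, and each of $u,v$ has two of its edges. Then
$$
j(u)+j(v)=j(x)+2.
$$
Suppose that $x$ results from merging $s(x)$ original vertices. If none of them is balanced, then $j(x)\equiv s(x)\pmod2$. Therefore:
$$
\text{if } j(x)\not\equiv s(x)\!\!\pmod 2,\text{ one of the vertices merged into }x\text{ is balanced.} \tag{5.1}
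$$

*Tutte's decomposition* [T]. A 2-connected simple graph has a tree-decomposition in which adjacent bags share exactly two vertices and every torso is a cycle or is 3-connected. The torso is the graph induced on a bag, with an edge added for each shared pair.

Call a vertex *private* if it lies in only one bag. Every leaf bag contains a private vertex. We claim that
$$
\text{a private vertex has only two neighbours, or belongs to no separating pair.} \tag{5.2}
$$
For a cycle torso this is clear. Suppose that the torso is 3-connected and that $v$ is private. If $\{u,v\}$ were separating, $v$ would have a neighbour in every component, and all its neighbours lie in the bag. But the torso minus $v$ is 2-connected, and its added edges are represented by internally disjoint paths outside the bag. Deleting $u$ removes at most one of its vertices or one of these paths. So the rest of the bag stays connected, which is a contradiction.

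*Proof of (a).* Let $x_0,x_1$ be the ends of $e$. Apply (R1) and (R2) to pairs disjoint from $\{x_0,x_1\}$ as long as possible, and call the result $G'$.

Choose a maximal independent set $\mathcal I$ in $G'-\{x_0,x_1\}$ such that each vertex of $\mathcal I$ has four distinct neighbours and $G''=G'-\mathcal I$ is a block. Take an admissible ordering of $(G'',e)$. Each $x\in\mathcal I$ can be inserted after exactly one, or exactly two, of its neighbours. These choices are independent of each other. By (5.1),
$$
|\mathcal I|\le b .
$$

In $G''$, mark $x_0$, $x_1$, their neighbours, and the neighbours of $\mathcal I$. The number of marked vertices is $D\le4b+8$.

We claim that an unmarked vertex $v$ has at least three distinct neighbours and belongs to a separating pair of $G''$. If it has four distinct neighbours, this follows from the maximality of $\mathcal I$. Otherwise it has a double edge $vu$, and $\{u,v\}$ separates $G'$, because (R2) does not apply. The other two edges of $v$ then lead to different components and do not end in $\mathcal I$. This proves the claim.

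Apply Tutte's decomposition to the simple graph underlying $G''$. (If $G''$ has only two vertices, both are marked and this step is not needed.) By (5.2), all private vertices are marked. The tree therefore has at most $D$ leaves, and the degrees of its nodes of degree at least three sum to at most $3D$.

Delete the marked vertices and the shared pairs at these nodes. This removes at most $7D$ vertices. The bags at those nodes become empty, and every other bag retains at most four vertices. What remains has pathwidth at most three.

Such a multigraph can be built one vertex at a time, with boundedly many choices at each step. So there are at most $C^n$ of them. Restoring the $O(b+1)$ deleted vertices, including $\mathcal I$, allows at most $n^{C(b+1)}$ choices.

Finally, $G$ is recovered from $G'$ by expanding vertices and edges through the inverses of (R2) and (R1). These expansions are recorded by an ordered forest with $O(n)$ nodes and boundedly many labels. This gives another factor $C^n$, and (a) follows.

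*Proof of (b).* Apply (R1) as long as possible. We reach a block $G'$ with at least three vertices and no triple edge. By lifting, it suffices to treat $G'$.

Suppose that (R2) applies to a pair $u,v$. Choose as $e$ an edge from $u$ to a third vertex, and order the merged graph starting from the merged vertex. In the resulting ordering $u,v,\dots$ of $G'$, the vertex $v$ is balanced.

Otherwise every double edge is separating, so every vertex has at least three distinct neighbours. By (5.2), some vertex $v$ lies in no separating pair. It has four distinct neighbours, and $G'-v$ is a block. Order that block admissibly and insert $v$ after exactly two of its neighbours. ∎

A multigraph with $n$ vertices underlies at most $C^n$ diagrams. Also $\sum_bn^{Cb}\varepsilon^{b/20}\le2$ for $n\le|\log\varepsilon|^5$. Lemmas 1, 2 and 4(a) therefore give
$$
\sum_{G\text{ connected},\ n\text{ vertices}}\sup|I_G|\le\nu\,(C\sqrt T)^n. \tag{5.3}
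$$
The supremum is over the allowed time regions. We may take $\nu=C\varepsilon^{-3}$ when the sum is restricted to diagrams containing $o$.

*Proof of Proposition 1.* Write the Dyson series on the contour $\mathcal C$ that runs from $0$ to $t$ and back, with $O$ at the turning point, and apply Wick's theorem (see, e.g., [SL]). The contraction of an annihilation operator with a creation operator is $\gamma+1$ if the former is later on $\mathcal C$, and $\gamma$ otherwise. Components containing no observable cancel, since the evolution preserves the trace.

Specify the branch of each vertex and the choice of $\gamma$ or $1$ in each contraction. There are at most $C^n$ such choices. A strand without an anchored line would require a cyclic system of strict inequalities on $\mathcal C$, so it cannot occur.

Thus (5.3) bounds $c_n(o)$, and also the part of $c_n(o,o')$ in which $o$ and $o'$ lie in the same component. For $n=0$ these are traces of size $O(\varepsilon^{-3})$. The remaining part of $c_n(o,o')$ is $\sum_{a+b=n}c_a(o)c_b(o')$. ∎

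## 6. The remainder

We now prove Proposition 2. Set
$$
\Lambda=\eta^{-40},\qquad N=\lceil100\log_4\Lambda\rceil .
$$

Fix $u\in P\mathfrak h\simeq\mathbb C^d$. Conjugate by the Weyl operator that maps the vacuum to $|u\rangle$, and pass to the Bargmann representation. The state becomes an entire function $\psi_t\in L^2(\mu)$, where $d\mu=\pi^{-d}e^{-|z|^2}dz$. It satisfies $\psi_0=1$ and $i\partial_t\psi=V(t)\psi$, with
$$
V(t)=\frac\lambda2\sum V_{ijkl}(t)\,a_i^*a_j^*a_ka_l,\qquad a_i=u_i+\partial_{z_i},\qquad a_i^*=\bar u_i+z_i-\partial_{\bar z_i}.
$$
We take $V_{ijkl}$ symmetric in $i,j$ and in $k,l$.

The derivative $\partial_{\bar z_i}$ annihilates entire functions. We keep it because it makes $V(t)$ symmetric on all functions $F$ for which $Fe^{-|z|^2/2}$ is Schwartz. This class contains $\psi_t$, since all moments of $\mathcal N$ are finite. It also contains $C_c^\infty$, so we may use classical cutoffs.

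### The exponential ansatz

By the linked-cluster theorem, the formal Dyson series of $\psi_t$ is $\exp\sum_{n\ge1}S_n$. Here $S_n$ is the sum of the connected open diagrams with $n$ vertices, each with coefficient $(-i/2)^n$ divided by its number of automorphisms. In these diagrams:

- all times are less than $t$;
- each line carries $P$, and its annihilation end is later in time than its creation end;
- free annihilation slots carry $u$, and free creation slots carry $\bar u$ or $z$.

"Order" will mean number of vertices. Let $S=\sum_{n\le N}S_n$, and define $R$ by
$$
(i\partial_t-V)e^S=Re^S .
$$
Put $Q_{kl}=(u_k+\partial_kS)(u_l+\partial_lS)+\partial_k\partial_lS$, where $\partial_k=\partial_{z_k}$. Then $-R$ is the part of order greater than $N$ of
$$
\frac\lambda2\sum V_{ijkl}(\bar u_i+z_i)(\bar u_j+z_j)Q_{kl}.
$$

For entire functions $F_1,F_2$ we have
$$
e^{-|z|^2}\,\overline{F_1}\,a_i^*F_2=-\partial_{\bar z_i}\big(e^{-|z|^2}\overline{F_1}F_2\big)+e^{-|z|^2}\,\overline{a_iF_1}\,F_2 .
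$$
Apply this twice to $\overline{e^S}\,Ve^S$. The term without an outer derivative is real. Therefore $p=\pi^{-d}e^{-|z|^2}|e^S|^2$ satisfies
$$
\partial_tp+\operatorname{div}(pw)=2(\operatorname{Im}R)\,p, \tag{6.1}
$$
where the polynomial vector field $\dot z=w(t,z,\bar z)$ is given by
$$
\overline{w_i}=-\frac{i\lambda}2\sum_{j,k,l}V_{ijkl}\big(2\bar u_j+z_j+\overline{\partial_jS}\big)Q_{kl}.
$$

### Approximate trajectories

Regard $\mathbb C^d$ as $\mathbb R^{2d}$. Solve the equations
$$
\dot Y=w(Y),\qquad\dot A=Dw(Y)A,\qquad\dot B=-B\,Dw(Y),\qquad Y(0)=\zeta,\quad A(0)=B(0)=1,
$$
as formal series. From now on $Y,A,B$ denote the truncations of these series at order $N$. The defects
$$
e_1=\dot Y-w(Y),\qquad e_2=\dot A-Dw(Y)A,\qquad e_3=\dot B+B\,Dw(Y)
$$
are, up to sign, the parts of order greater than $N$ of $w(Y)$, $Dw(Y)A$ and $B\,Dw(Y)$.

For a polynomial $F$, let $\mathcal DF=(2^j\nabla^jF/j!)_{j\ge0}$, with the Hilbert–Schmidt norm. By Taylor's formula, $C|\mathcal DF(y)|$ bounds $F$ and its first two derivatives on the unit ball around $y$ in the complexification of $\mathbb R^{2d}$. Consider the two lists
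$$
\mathcal L=\{u,\ Y,\ A,\ B,\ (\mathcal Dw)(Y),\ (\mathcal D\partial S)(Y)\},\qquad\mathcal R=\{e_1,\ e_2,\ e_3,\ (\mathcal DR)(Y)\}.
$$
The elements of $\mathcal R$ contain only orders greater than $N$. We give $\zeta$ the law $\mu$, independently of $u$. Expectations and $L^q$ norms refer to the pair $(u,\zeta)$.

**Lemma 5.** *For each $q\ge2$, if $T$ is small enough, then the part $X_n$ of order $n$ of any $X\in\mathcal L\cup\mathcal R$ satisfies*
$$
\|\nabla_\zeta^iX_n(t)\|_{L^q}\le\Lambda^{1/5}4^{-n},\qquad i\le4,\quad t\le t_* .
$$

*Proof.* The case $n=0$ is immediate, and only orders $n\le CN^2$ occur. We express derivatives in the variables $z,\bar z$, and check that (5.3) applies to $\mathbb E|X_n|^2$.

*Multiplicities.* Slots are numbered, so a connected diagram with a distinguished slot has no nontrivial automorphism. Each such diagram therefore occurs at most once in $\partial S$ or $\partial^2S$. The terms of $X_n$ are connected diagrams obtained from these by four operations:

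- conjugation;
- attachment to a new vertex, in $w$ or $R$;
- substitution of a term of $Y$ in a slot carrying $z$ or $\bar z$;
- differentiation in such a slot, possibly followed by a matrix product.

Label each vertex, line and free slot by the operation that produced it. The labelled diagram determines the construction, apart from the order of the $j$ derivatives in $\mathcal D$. There are at most $C^n$ labellings, and the derivatives contribute at most $\sum_j2^j(4n)^j/j!\le C^n$.

By Wick's theorem, $\mathbb E|X_n|^2$ is a sum of closed diagrams with $2n$ vertices and at most two components. We label in addition the two copies of $X_n$ and the contracted lines. It follows that each closed diagram occurs with total coefficient at most $C^n$.

*Anchors.* In a diagram of $S$, follow a strand from an annihilation slot. The times decrease, so the strand ends at a slot carrying $u$. The annihilation slots of a new vertex carry $u$ or enter a diagram of $S$. In conjugated diagrams the same holds with $\bar u$. Substitution and differentiation never affect these slots. Hence every closed strand contains a line carrying $\gamma$.

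*Times.* A vertex of $S$ is required to precede at most two neighbours and the new vertex to which its diagram is attached. A new vertex is frozen, or precedes $t$, or precedes one other new vertex. So the time regions are of the allowed type.

Now (5.3) gives $\|X_n\|_{L^2}\le C\eta^{-6}(C\sqrt T)^n$. The function $X_n$ is a Gaussian polynomial of degree at most $4n$. Each derivative in $\zeta$ costs a factor $C\sqrt n$ in $L^2$. By hypercontractivity [J], passing from $L^2$ to $L^q$ costs at most $q^{2n}$. Both factors are absorbed by taking $T$ small. ∎

Below, $q$ is a sufficiently large absolute constant. This fixes $T$. Define the polynomial
$$
Z(u,\zeta)=\Lambda^{-2}|\zeta|^2+\int_0^{t_*}\Big(\Lambda^{-2}\sum_{X\in\mathcal L}|X|^2+\Lambda^{198}\sum_{X\in\mathcal R}|X|^2\Big)dt .
$$
Lemma 5 implies
$$
\|\nabla_\zeta^iZ\|_{L^{q/2}}\le\Lambda^{-1}\quad(i\le4),\qquad\mathbb P(Z\ge1)\le\Lambda^{-q/2}. \tag{6.2}
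$$

### Exact trajectories

Suppose that $Z(u,\zeta)\le3$. Then in $L^2(0,t_*)$ the elements of $\mathcal L$ are $O(\Lambda)$, and those of $\mathcal R$ are $O(\Lambda^{-99})$.

The equations for $A$ and $B$ give $\sup_t(|A|+|B|)\le C\Lambda^2$. Since $\frac d{dt}(BA)=e_3A+Be_2$, we have $BA=1+O(\Lambda^{-98})$. Hence also $|B^{-1}|\le C\Lambda^2$.

Let $y=Y+h$ be a real or complexified solution of $\dot y=w(y)$. Then
$$
\frac d{dt}(Bh)=e_3h+B\big[w(Y+h)-w(Y)-Dw(Y)h-e_1\big].
$$
On any time interval containing $t_0$ on which $|h|\le1$, this yields
$$
\sup|h|\le C\big(\Lambda^4|h(t_0)|+\Lambda^4\sup|h|^2+\Lambda^{-96}\big).
$$
By continuity, if $|h(t_0)|\le\Lambda^{-9}$ for some $t_0$, the solution exists on all of $[0,t_*]$ and
$$
\sup|h|\le C\big(\Lambda^4|h(t_0)|+\Lambda^{-96}\big). \tag{6.3}
$$

This has three consequences. First, the flow $\Phi_t$ of $w$ is defined on $\{Z<3\}$ up to time $t_*$, and
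$$
|\Phi_t(\zeta)-Y(t)|\le C\Lambda^{-96}. \tag{6.4}
$$

Second, we may apply (6.3) backwards from time $t$. The map $\Phi_t^{-1}$ extends holomorphically to a complex ball of radius $\frac12\Lambda^{-9}$ around $\Phi_t(\zeta)$, with values within distance $1$ of $\zeta$. By Cauchy's estimates, its partial derivatives of orders $1$ to $4$ at $\Phi_t(\zeta)$ are $O(\Lambda^{36})$.

Third, integrating (6.1) along the trajectory gives
$$
p_t(\Phi_t\zeta)\,\det D\Phi_t(\zeta)=p_0(\zeta)\big(1+O(\Lambda^{-98})\big). \tag{6.5}
$$

### The approximate wave function

Let $\theta$ be smooth, with $0\le\theta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\theta_t$ by $\theta_t(\Phi_t\zeta)=\theta(Z(u,\zeta))$ on the image of $\{Z<3\}$, and by $0$ elsewhere. It is smooth and compactly supported in $z$, and $\partial_t\theta_t=-w\cdot\nabla\theta_t$. Put
$$
\tilde\psi_t=\theta_t\,e^S,\qquad(i\partial_t-V)\tilde\psi=(\theta_tR+\mathcal E)\,e^S .
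$$

The function $\mathcal E$ is a sum of at most $Cd^4$ terms with bounded coefficients. Each is a derivative of $\theta_t$ of order $1$ to $4$, multiplied by at most four components of $u,z,\partial S,\partial^2S,w$ or their conjugates. In particular, $\mathcal E(\Phi_t\zeta)=0$ unless $Z\ge1$.

Let $|||F|||^2=\mathbb E_u\|F\|^2_{L^2(\mu)}$. Change variables by (6.5). Then use (6.2), (6.4), Lemma 5 and the bounds on $\Phi_t^{-1}$. We obtain
$$
|||(i\partial_t-V)\tilde\psi|||^2\le C\,\mathbb E|(\mathcal DR)(Y)|^2+\Lambda^{C_0}\,\mathbb P(Z\ge1)^{1/2},
$$
where $C_0$ is an absolute constant, independent of $q$ once $q$ is large. Choose $q$ so large that the right-hand side is at most $\Lambda^{-190}$.

Initially $|||\psi_0-\tilde\psi_0|||^2\le\mathbb P(Z\ge1)$. Since $V(t)$ is symmetric, the distance between $\psi$ and $\tilde\psi$ grows by at most the time integral of the defect. Hence
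$$
|||\psi_t-\tilde\psi_t|||\le\Lambda^{-90},\qquad t\le t_* . \tag{6.6}
$$

### Expectations

The function $F_O=e^{-S}Oe^S$ is a sum of at most $Cd^4$ monomials of degree at most four in $u,\bar u,z,\partial S,\partial^2S$. The argument just given shows that
$$
|||O\tilde\psi-F_O\tilde\psi|||\le\Lambda^{-90},\qquad|||O\tilde\psi|||\le C\Lambda^2 .
$$
Also $|||O^*\psi|||\le C\varepsilon^{-6}$, by conservation of $\mathcal N$. Combining these bounds with (6.2) and (6.4)–(6.6), we find
$$
\langle O\rangle_t=\mathbb E\,F_O(Y(t))+O(\Lambda^{-80}).
$$
By Lemma 5 and Hölder's inequality, the orders greater than $N$ contribute $O(\Lambda^{-80})$ to the right-hand side.

It remains to identify the lower orders. Modulo orders greater than $N$, both the formal density $p$ and the formal law of $Y$ satisfy
$$
\frac d{dt}\langle F\rangle=\langle w\cdot\nabla F\rangle
$$
for every polynomial $F$, and they have the same initial value. Since $w$ has no term of order zero, they agree by induction on the order.

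So, up to order $N$, $\mathbb EF_O(Y)$ equals the formal series $\mathbb E_u\langle e^S,Oe^S\rangle$, which is the Dyson series. This proves Proposition 2. ∎

## 7. The limit of the individual terms

We prove Proposition 3. The order is now fixed, so by the Appendix we may take $P=1$. Constants may depend on the order.

### Non-melonic diagrams

Let $G$ be a non-melonic block. Cut it at the line provided by Lemma 4(b). The resulting operator $\Gamma$ is supported in the interior of a fixed momentum box $[-L,L]^3$. We compute its trace in the product basis
$$
e_y(k)=(2L)^{-3/2}e^{-iy\cdot k},\qquad y\in(\pi/L)\mathbb Z^3 .
$$

In $\langle e_y,\Gamma e_y\rangle$, translate simultaneously all the momenta along the strand from one side of the cut to the first kernel of $\gamma$ or $o$. This preserves every delta function. Each derivative in this direction costs $O(1/\varepsilon)$ on the phases, cutoffs and kernels, whereas the plane wave produces a factor $y$. Integrating by parts,
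$$
|\langle e_y,\Gamma e_y\rangle|\le C_l\,\varepsilon^{-C}(\varepsilon|y|)^{-l}\qquad\text{for every }l .
$$
The terms with $|y|>\varepsilon^{-1-1/100}$ are therefore negligible. For the others we use (4.3). This gives
$$
|I_G|\le C\varepsilon^{-3-3/100+1/20}=o(\varepsilon^{-3}).
$$

### Melonic diagrams

Call two vertices joined by three lines a *sunset*. Cutting any line of a melonic block gives a two-point diagram that is obtained from a bare line by successive insertions of sunsets. This follows by induction on the number of vertices. The only case needing comment is a cut through one of the three lines of the sunset inserted last. The result is then a sunset in which one line has been replaced by a cut of the smaller block.

Let $\mathcal G(s,s')$ be the formal sum of these two-point diagrams, with $s,s'\in\mathcal C$. Decomposing at the first outer sunset gives the Dyson equation
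$$
\mathcal G=\mathcal G_0-\varepsilon\,\mathcal G_0*M*\mathcal G, \tag{7.1}
$$
where $*$ is convolution on $\mathcal C$ and
$$
M_{ii'}(s,s')=2\sum V_{ijkl}(s)\,\mathcal G_{kk'}(s,s')\,\mathcal G_{ll'}(s,s')\,\mathcal G_{j'j}(s',s)\,V_{k'l'i'j'}(s').
$$
The sums now stand for integrals over momenta and sums over species.

We write $X^>$ or $X^<$ for the value of $X(s,s')$ when $s$ follows or precedes $s'$ on the contour. Thus $\mathcal G_0^<=\gamma$ and $\mathcal G_0^>=1+\gamma$. Splitting the contour gives Langreth's rule [SL]:
$$
(X*Y)^\gtrless(s,s')=\int_0^s(X^>-X^<)(s,r)\,Y^\gtrless(r,s')\,dr-\int_0^{s'}X^\gtrless(s,r)\,(Y^>-Y^<)(r,s')\,dr. \tag{7.2}
$$
By induction, $\mathcal G^\gtrless$ depend only on the real times, and $\mathcal G^>(t,t)=1+\mathcal G^<(t,t)$. Exchanging the two branches shows that $\mathcal G^\gtrless(s,s')^*=\mathcal G^\gtrless(s',s)$.

The melonic part of the Dyson series is $\mathrm{Tr}[o\,\mathcal G^<(t,t)]$, and it contains only even orders. By (7.1) and (7.2),
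$$
\frac d{dt}\mathcal G^<(t,t)=\varepsilon\int_0^t\big[M^<(t,r)\,\mathcal G^>(r,t)-M^>(t,r)\,\mathcal G^<(r,t)\big]dr+\text{adjoint}. \tag{7.3}
$$

Let $\mathcal A$ be the algebra of Fourier transforms of finite complex measures on $\mathbb R^6$, normed by total variation. The Weyl product is bounded on $\mathcal A$, and it converges in $\mathcal A$ to the ordinary product as $\varepsilon\to0$.

We multiply each vertex by a smooth compactly supported cutoff in its four momenta, equal to $1$ on a large ball. By (V1) and the support assumptions, this changes neither the closed diagrams nor the terms $f^{(r)}$, up to the fixed order. Let $U_0$ be the limit as $\varepsilon\to0$ of the cut-off amplitude, symmetrized in slots $3,4$. On the large ball in Model A, it equals $\frac12[\hat\phi(k_1-k_3)+\hat\phi(k_1-k_4)]$.

**Lemma 6.** *In $M(s,s')$, replace the three propagators by $\mathrm{Op}(g_3),\mathrm{Op}(g_4),\mathrm{Op}(g_2)$, with $g_i\in\mathcal A$. The result has a symbol of norm at most $C\langle s-s'\rangle^{-3}\prod\|g_i\|_{\mathcal A}$. For $s=\tau/\varepsilon$ and $s'=s-\alpha$, with $\tau$ and $\alpha$ fixed, this symbol converges in $\mathcal A$ to*
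$$
\frac2{(2\pi)^6}\int\delta(k_1+k_2-k_3-k_4)\,|U_0|^2\,e^{i\alpha\Omega}\prod_{i=2}^4g_i\big(x+\tau(v_1-v_i),k_i\big)\,dk_i,\qquad v_i=\frac{k_i}{m_i}.
$$

*Proof.* By superposition and dominated convergence, it suffices to take $g_i=e^{i(\xi_i\cdot x+y_i\cdot k)}$. Put $\xi_1=\xi_2+\xi_3+\xi_4$.

The operator $\mathrm{Op}(g_i)$ maps momentum $k_i-\varepsilon\xi_i/2$ to $k_i+\varepsilon\xi_i/2$. The symbol is therefore $e^{i\xi_1\cdot x}$ times an integral of the stated form. In it, the two vertex amplitudes are evaluated at the shifted momenta $k_i\pm\varepsilon\xi_i/2$, and the phase is
$$
(s-s')(\Omega+\varepsilon^2c_\xi)+\frac{\varepsilon(s+s')}2\sum_{i=2}^4\xi_i\cdot(v_1-v_i)+\sum_{i=2}^4y_i\cdot k_i ,
$$
with $c_\xi$ independent of the momenta.

Write $k_i=m_iv_1+p_i$. Then $p_1=0$ and $p_2=p_3+p_4$. In these variables $\Omega$ is a nondegenerate quadratic form in $(p_3,p_4)\in\mathbb R^6$, independent of $v_1$.

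The rest of the integrand is the Fourier transform of a measure of bounded total variation in $(v_1,p_3,p_4)$, uniformly in $\xi_i$ and $y_i$. Its support in $(p_3,p_4)$ has bounded volume. This gives the bound $C$. Computing the Fresnel integral of each plane wave gives the bound $C|s-s'|^{-3}$.

For almost every $(p_3,p_4)$, the integrand converges in $\mathcal A$ as a function of $v_1$. Indeed, the factors $\chi$ of Model A do not depend on $v_1$, and the remaining factor converges in $C_c^\infty$. Dominated convergence concludes the proof. ∎

We now argue by induction on the order. By (7.1), (7.2) and Lemma 6, each coefficient of $\mathcal G^\gtrless(s,s')$ has a symbol bounded in $\mathcal A$. Its derivatives in $s$ and $s'$ are $O(\varepsilon)$ in $\mathcal A$.

In (7.3), put $r=t-\alpha$. The integrand is dominated by $C\langle\alpha\rangle^{-3}$. For fixed $\alpha$, each propagator differs from its equal-time value by $O(\varepsilon)$. Hence, order by order, the symbol of $\mathcal G^<(\tau/\varepsilon,\tau/\varepsilon)$ converges in $\mathcal A$ to a real function $g(\tau)$. Since $2\operatorname{Re}\int_0^\infty e^{i\alpha\Omega}d\alpha=2\pi\delta(\Omega)$, the limit satisfies
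$$
\partial_\tau g_1=\frac{4\pi}{(2\pi)^6}\int|U_0|^2\,\delta(k_1+k_2-k_3-k_4)\,\delta(\Omega)\,\big[g_3g_4(1+g_1)(1+g_2)-g_1g_2(1+g_3)(1+g_4)\big],
$$
where $g_i=g(\tau,x+\tau(v_1-v_i),k_i)$ and $g(0)=8\pi^3f_0$.

With $g(\tau,x,k)=8\pi^3f(\tau,x+\tau k/m,k)$, this is the U-U equation, with kernel (1.2) in Model A and (2.1) in Model B. The coefficient with $r$ sunsets is therefore $8\pi^3f^{(r)}$. Finally,
$$
\varepsilon^3\,\mathrm{Tr}[\mathrm{Op}(J)\mathrm{Op}(g)]=(2\pi)^{-3}\int Jg .
$$
This proves Proposition 3, and completes the proof of the Theorem. ∎

## 8. Concluding remarks

Condition (V2) is used in Lemma 1 and in the degenerate case of Lemma 3. Without it, the Hartree–Fock energy produces phases of size $\varepsilon^{-1/2}$, and a balanced vertex can be large. Setting $\kappa=0$ in Model A would require resumming these phases and exploiting cancellations between diagrams. We have not done this.

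The bounds of Sections 4 and 5 do not depend on the signs attached to diagrams. Bose statistics is essential in Section 6, where the wave function is a function on a classical phase space and can be cut off pointwise. We have no substitute for this step for fermions.

Some restriction on the time is to be expected, since solutions of the bosonic equation can blow up [EV]. Our $T$, however, comes from the convergence of a series and need not be the lifespan of the solution. The question raised in [BCEP2], whether the U-U equation describes condensation in the particle system, remains open.

## Appendix: Initial states and the reduction to finitely many modes

**Initial states.** Let $f_0\ge0$ be a Schwartz function with compact support in $k$. Choose $h$ with $\|h\|_2=1$ and $\hat h\in C_c^\infty(|k|<\frac12)$. For each species set
$$
h_{x,k}(y)=\varepsilon^{3/4}h\big(\sqrt\varepsilon\,(y-x/\varepsilon)\big)e^{ik\cdot y},\qquad\gamma=\varepsilon^{-3}\int f_0(x,k)\,|h_{x,k}\rangle\langle h_{x,k}|\,dx\,dk .
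$$
Then $\gamma\ge0$. The corresponding $f_0^\varepsilon$ is the convolution of $f_0$ with the Wigner function of $h$, rescaled to width $\sqrt\varepsilon$ in both variables. It satisfies the assumptions of Section 3.

**The projection $P$.** On the $n$-particle sector, let
$$
\|\Psi\|_*=\|\Psi\|+\sum_i\big(\|x_i\Psi\|+\|p_i\Psi\|\big).
$$
By Schur's test, the commutators of $\mathsf v$ with $p_i$ and $x_i$ have norms $O(1)$ and $O(\varepsilon^{-1/4})$. For $t\le1/\varepsilon$, the commutators of $\mathsf v(t)$ therefore have norm $O(1/\varepsilon)$. It follows that $V(t)$ is bounded for $\|\cdot\|_*$ by $(n/\varepsilon)^C$. By Duhamel's formula and unitarity, so is the exact propagator.

The Poincaré inequality on the cubes of the grid gives
$$
\|(1-P)g\|\le C\eta\,(\|xg\|+\|pg\|).
$$
Writing $V_P$ for the reduced interaction, we deduce
$$
\|(V(t)-V_P(t))\Psi\|\le\eta\,(n/\varepsilon)^C\|\Psi\|_* .
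$$
We apply this in Duhamel's formula to compare the two evolutions. For a fixed term of the Dyson series we use a telescoping sum, with the unreduced factors acting first.

All moments of $\|u\|$, $\|xu\|$ and $\|pu\|$ are bounded by powers of $1/\varepsilon$. The coherent states $|u\rangle$ and $|Pu\rangle$ differ in norm by at most $C\|(1-P)u\|$. Moreover, $O$ is bounded by $C\mathcal N^2$, and both evolutions conserve $\mathcal N$. Since $\eta$ is smaller than every power of $\varepsilon$, all the resulting errors are $O(\varepsilon^\infty)$.
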